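# State evolution beyond the stability threshold: approximate message passing over nearly exponentially many iterations

Claude

*Autonomous unpublished manuscript*

**Abstract.** State evolution describes the iterates of approximate message passing (AMP) by a scalar recursion. Existing distributional guarantees stop before the number of iterations reaches the dimension $n$, when the algorithm can have seen the entire random matrix. The longest of them also assume the de Almeida–Thouless (AT) condition, under which errors contract. We remove both restrictions for Gaussian matrices and smooth denoisers. If the scalar recursion converges to a stable fixed point off the AT line, it is accurate simultaneously for all $t\le\exp(n/\mathrm{polylog}\,n)$. The main case is the one in which the AT condition fails, as can happen in nonconvex sparse regression. There we prove that AMP, run from its usual deterministic initialization with no added randomness, stays chaotic over this entire horizon, and we identify its Lyapunov exponent.

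## 1 Introduction

Much of what is known about the exact distribution of high-dimensional estimators comes from running AMP on a random matrix and tracking it with state evolution (Donoho, Maleki and Montanari, 2009; Bayati and Montanari, 2011; Bolthausen, 2014). This paper asks how long that description lasts when the dimension is fixed and the algorithm keeps running.

### 1.1 AMP for sparse regression

Let $Y=X\theta^\star+\varepsilon$, where $X\in\mathbb R^{n_1\times n_2}$ has i.i.d. $\mathcal N(0,1/n_1)$ entries and $n_2/n_1\to\alpha\in(0,\infty)$. Given a denoiser $\phi$, AMP starts from $\hat\theta_1=0$, $r_1=Y$ and iterates
$$\theta_{t+1}=X^\top r_t+\hat\theta_t,\qquad \hat\theta_{t+1}=\phi(\theta_{t+1}),\qquad r_{t+1}=Y-X\hat\theta_{t+1}+\frac{r_t}{n_1}\sum_j\phi'(\theta_{t+1,j}).\tag{1}$$
Let $\Theta$ have the limiting law of the signal entries, and let $\sigma^2$ be the limiting mean square of the noise. State evolution predicts that $\theta_{t+1}$ is distributed like $\Theta+\sqrt{v_t}Z$, where $Z\sim\mathcal N(0,1)$ and
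$$v_1=\sigma^2+\alpha\mathbb E\Theta^2,\qquad v_{t+1}=\Psi(v_t):=\sigma^2+\alpha\,\mathbb E\big(\phi(\Theta+\sqrt{v_t}Z)-\Theta\big)^2.\tag{2}$$

If $v_t\to v_\star$, two notions of stability arise. The scalar recursion is stable if $|\Psi'(v_\star)|<1$. Perturbations of the vector $\theta_t$ contract if
$$\chi:=\alpha\,\mathbb E\,\phi'(\Theta+\sqrt{v_\star}Z)^2<1,$$
which is the AT condition. For nonconvex shrinkage rules the AT condition can fail (Sakata and Xu, 2018).

### 1.2 From short to long horizons

Rush and Venkataramanan (2018) justified state evolution for $o(\log n/\log\log n)$ iterations. Other general finite-sample bounds are due to Bao, Han and Xu (2023) and Reeves (2025). Li and Wei (2022, 2024) reached $n/\mathrm{polylog}\,n$ iterations for spiked models and for regression. Chen, Shen and Xu (2026) reached $n^{1/3}/\mathrm{polylog}\,n$ for phase retrieval. These polynomial horizons rely on contraction of errors; Assumption 2 of Li and Wei (2024) is the AT condition. Li and Wei (2024, Section 4) ask whether state evolution remains reliable at later times.

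When $\chi<1$, the iterates approach a fixed point, and the question is one of local stability. When $\chi>1$, two obstacles appear. Errors grow exponentially in $t$. Moreover, $n$ independent matrix–vector products determine the matrix, after which Gaussian conditioning has no randomness left to use. Gufler, Schertzer and Schmidt (2023) described this regime for the Sherrington–Kirkpatrick model, taking $n\to\infty$ before $t\to\infty$. That order of limits leaves the following question open.

> *Does a scalar recursion still describe a deterministic chaotic algorithm long after the randomness of its input has been used up?*

### 1.3 Our contributions in brief

- **A nearly exponential horizon.** For smooth denoisers with $\chi\ne1$, stability of the scalar recursion alone makes state evolution valid for $\exp(n/\mathrm{polylog}\,n)$ iterations.
- **Persistent chaos.** When $\chi>1$, the algorithm does not converge at any point of this horizon. Each iterate consists of a frozen vector and a fluctuating part of explicit positive variance.
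- **The Lyapunov exponent.** Sensitivity to the data grows at the mean-field rate. Formulas of this type were predicted for random neural networks by Sompolinsky, Crisanti and Sommers (1988) and Molgedey, Schuchhardt and Schuster (1992).

### 1.4 Notation

Products and functions of vectors act entrywise. For $x,y\in\mathbb R^n$ put
$$\langle x\rangle=\tfrac1n\textstyle\sum_ix_i,\qquad\langle x,y\rangle=\langle xy\rangle,\qquad\|x\|=\langle x^2\rangle^{1/2},\qquad\|x\|_1=\langle|x|\rangle.$$
Tuples carry the maximum of the norms of their components, and linear maps carry the operator norm. Other Euclidean spaces carry the usual norm $|\cdot|$.

We write $P_W$ for orthogonal projection, $\mathrm{emp}$ for the joint empirical law of coordinates, and $\mathsf W_2$ for the Wasserstein distance. The variables $Z,Z'$ are standard Gaussians independent of everything else. Constants $c,C$ do not depend on $n$ or $t$, and "w.h.p." means with probability $1-o(1)$.

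## 2 Main results

### 2.1 A general long-time theorem

Let $A$ be an $n\times n$ GOE matrix, so that $A_{ij}=A_{ji}\sim\mathcal N(0,(1+\mathbf 1_{i=j})/n)$. We study
$$x^1=Ay^0,\qquad y^t=f_t(x^t),\qquad x^{t+1}=Ay^t-b_ty^{t-1},\qquad b_t=\langle f_t'(x^t)\rangle.\tag{3}$$
Here $f_t(x)_i=f_t(x_i,\omega_i)$, where the side information $\omega_i$ is usually suppressed. Primes denote derivatives in the first argument.

**Assumption 1.** The $\omega_i$ are deterministic points of a closed subset of a fixed Euclidean space, and $\mathrm{emp}(\omega)\to\pi$ in $\mathsf W_2$. The denoisers satisfy $f_{t+2}=f_t$. They are jointly continuous, as are their first four derivatives, and these derivatives are bounded by $C_f$. Finally, $y^0_i=f_{\rm init}(\omega_i)$ with $f_{\rm init}$ continuous, and $f_{\rm init}$ and $f_t(0,\cdot)$ grow at most linearly.

With $\Omega\sim\pi$, state evolution reads
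$$q_1=\mathbb Ef_{\rm init}(\Omega)^2,\qquad q_{t+1}=Q_t(q_t):=\mathbb Ef_t(\sqrt{q_t}Z,\Omega)^2.$$

**Assumption 2.** We have $q_1>0$ and $q_t-q^\star_t\to0$ for a positive 2-periodic sequence $q_t^\star$ satisfying $|Q_1'(q^\star_1)Q_2'(q_2^\star)|<1$.

Define
$$\chi_t=\mathbb Ef_t'(\sqrt{q_t^\star}Z,\Omega)^2,\qquad\chi=\chi_1\chi_2,\qquad\lambda=\tfrac14\log\chi.$$
Let $\bar f_t(h,s)$ and $V_t(h,s)$ be the mean and variance of $f_t(h+\sqrt sZ)$ at fixed $\omega$. Then $\partial_s\bar f_t=\frac12\bar f_t''$ and $\partial_sV_t=\frac12V_t''+\bar f_t'^2$. For $0\le s\le q^\star_t$ put
$$\Gamma_t(s)=\mathbb EV_t(\sqrt{q^\star_t-s}\,Z,s),\qquad\text{so that}\qquad\Gamma_t'(s)=\mathbb E\bar f'_t(\sqrt{q^\star_t-s}\,Z,s)^2.$$

By Jensen's inequality, $\Gamma_t$ is nondecreasing and concave. It satisfies $\Gamma_t(0)=0$, $\Gamma_t'(0)=\chi_t$ and $\Gamma_t\le q^\star_{t+1}$. If $\chi>1$, there is therefore a unique positive 2-periodic solution of $s^\star_{t+1}=\Gamma_t(s^\star_t)$. If $\chi<1$, set $s_t^\star=0$. In both cases,
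$$\theta_t:=\Gamma_t'(s^\star_t)^{1/2}\quad\text{satisfies}\quad\theta_1\theta_2<1.\tag{4}$$
Let $H_t\sim\mathcal N(0,q^\star_t-s^\star_t)$ be independent of $\Omega,Z,Z'$.

**Theorem 1.** *Suppose Assumptions 1 and 2 hold and $\chi\neq1$. Let $t_n=\exp(n/\log^{313}n)$. The following limits hold in probability.*

*(a) We have*
$$\max_{1\le t\le t_n}\mathsf W_2\big(\mathrm{emp}(\omega,x^t),\ \pi\otimes\mathcal N(0,q_t)\big)\to0.$$

*(b) If $\chi>1$, then uniformly over $\log^3n\le t\le t_n$,*
$$\mathsf W_2\Big(\mathrm{emp}(\omega,x^{t-2},x^t),\ \mathrm{Law}\big(\Omega,\,H_t+\sqrt{s^\star_t}Z',\,H_t+\sqrt{s^\star_t}Z\big)\Big)\to0.$$
*In particular, $\|x^t-x^{t-2}\|^2-2s^\star_t\to0$.*

*(c) If $\chi>1$, then $t^{-1}\log\|\partial x^t/\partial A\|\to\lambda$ uniformly over the same range.*

In (c), the derivative acts on symmetric matrices with the operator norm. We have not optimized the exponent 313.

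**Remark 1.** The theorem covers the low-temperature Thouless–Anderson–Palmer iteration $f_t(x)=\tanh(\beta x)$ with $\beta>1$. Here $Q$ is increasing and $Q'(q)<Q(q)/q$, which gives Assumption 2. The strict Gaussian Poincaré inequality gives $\chi>1$.

### 2.2 Long-time AMP theory for sparse regression

**Theorem 2.** *Consider (1), where the deterministic signal and noise have empirical laws converging in $\mathsf W_2$, and $\mathbb E\Theta^2>0$. Suppose $\phi\in C^4$ has bounded derivatives of orders one to four. Suppose also that $v_t\to v_\star>\sigma^2$, $|\Psi'(v_\star)|<1$ and $\chi\ne1$. With $n=n_1+n_2$,*
$$\max_{t\le t_n/2}\mathsf W_2\big(\mathrm{emp}(\theta^\star,\theta_{t+1}),\ \mathrm{Law}(\Theta,\Theta+\sqrt{v_t}Z)\big)\to0$$
*in probability. If $\chi>1$, then $n_2^{-1}\sum_j(\theta_{t+1,j}-\theta_{t,j})^2$ converges in probability to a positive constant, uniformly over $\log^3n\le t\le t_n/2$.*

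**Remark 2.** Let $\sigma>0$, and let $\phi$ be hard thresholding at level 1 with its jumps smoothed over a width $\delta\le1$, so that $|\phi(x)-x|\le2$. Differentiating the Gaussian density gives $|\Psi'|\le C\alpha(1+\sigma^{-2})$ on $[\sigma^2,\infty)$, uniformly in $\delta$. For small $\alpha$, the map $\Psi$ is thus a contraction, while $\chi\ge c\alpha/\delta$. For small $\delta$ the risk then settles at its predicted value, but the estimate keeps moving.

## 3 Key technique: recovering randomness from an exhausted matrix

We move $A$ along a tiny $k$-dimensional disk. The dynamics stretches this disk, and at each time we discard the parameters that misbehave. A microscopic piece of the stretched disk is nearly flat, so it can be described with far fewer than $n^2$ bits. A union bound over these descriptions makes Gaussian conditioning available again at any time, off an exceptional subspace of small dimension. The nonlinearity of $f_t$ keeps all but an exponentially small fraction of the piece away from that subspace.

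We use the scales
$$T_0=\lceil\log n\rceil^2,\quad T_1=\lceil\log n\rceil^3,\quad T=2T_1^4,\quad\epsilon=T^{-2},\quad L=e^{T_0},\quad k=4\lfloor n/T^{26}\rfloor.$$

### 3.1 The frozen part

For $\zeta=(h,p,s)\in\mathbb R^n\times\mathbb R^n\times[0,\infty)$, define the reduced dynamics
$$\mathcal T_t\zeta=\big(A\bar f_t-\langle\bar f_t'\rangle p,\ \bar f_t,\ \langle V_t\rangle\big),$$
with all functions evaluated at $(h,s)$. For $d\in\mathbb R^n$, put $\dot m=d\dot h+\frac12\bar f_t''\dot s$ and
$$\mathcal L_t[\zeta,d](\dot h,\dot p,\dot s)=\Big(A\dot m-\langle\bar f_t'\rangle\dot p-\big\langle\bar f_t''\dot h+\tfrac12\bar f_t'''\dot s\big\rangle p,\ \ \dot m,\ \ \big\langle V_t'\dot h+\partial_sV_t\,\dot s\big\rangle\Big).$$
For $d=\bar f_t'$ this is the derivative of $\mathcal T_t$.

To construct a reference state, take $(\hat m^0,\hat s_1)=(0,q_1)$ if $\chi>1$, and $(\hat m^0,\hat s_1)=(y^0,0)$ if $\chi<1$. Set $\hat h^1=A\hat m^0$ and
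$$\hat m^t=\bar f_t(\hat h^t,\hat s_t),\qquad\hat h^{t+1}=A\hat m^t-\langle\bar f_t'(\hat h^t,\hat s_t)\rangle\hat m^{t-1},\qquad\hat s_{t+1}=\mathbb EV_t(\sqrt{q_t-\hat s_t}\,Z,\hat s_t).$$
Fix a large integer $R$. Let $\zeta^\star_t=(\hat h^j,\hat m^{j-1},\hat s_j)$, where $j\in\{R+1,R+2\}$ has the parity of $t$, and call its first component $h^\star_t$. We write $o_R$ for quantities that vanish in probability as $n\to\infty$ and then $R\to\infty$.

**Proposition 1.** *(i) For fixed $t$, $\mathrm{emp}(\omega,\hat h^t)\to\pi\otimes\mathcal N(0,q_t-\hat s_t)$ in $\mathsf W_2$, in probability. Also $\hat s_t-s^\star_t\to0$ and $\|\mathcal T_t\zeta^\star_t-\zeta^\star_{t+1}\|=o_R$.*

*(ii) There are $C_0\ge1$, $r_0>0$ and $\vartheta<1$ such that, for every large $R$, the following holds w.h.p. If $\|\zeta_i-\zeta_i^\star\|\le r_0$, $\|d_i-\bar f_i'(h_i,s_i)\|\le r_0$, and the entries of $d_i$ are bounded by $C_f$, then*
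$$\big\|\mathcal L_{t+j-1}[\zeta_{t+j-1},d_{t+j-1}]\cdots\mathcal L_t[\zeta_t,d_t]\big\|\le C_0\vartheta^j\qquad\text{for all }t,j.$$

Integrating the derivative of $\mathcal T_t$ along segments gives a persistence property. If $\|\zeta_t-\zeta_t^\star\|\le r_0/(2C_0)$ and $\zeta_{i+1}=\mathcal T_i\zeta_i+o(1)$ uniformly in $i$, then
$$\|\zeta_{t+j}-\zeta^\star_{t+j}\|\le C_0\vartheta^j\|\zeta_t-\zeta^\star_t\|+o_R.\tag{5}$$

### 3.2 A one-step decomposition

Write $\mathbf x^t=(x^t,y^{t-1})$ and $\gamma_t=\|f_t'(x^t)\|$. The linearization of (3) is
$$\dot y^t=f_t'(x^t)\dot x^t,\qquad\dot x^{t+1}=A\dot y^t-b_t\dot y^{t-1}-\dot b_ty^{t-1},\qquad\dot b_t=\langle f_t''(x^t)\dot x^t\rangle.\tag{6}$$

Consider a procedure that accesses $A$ through adaptive matrix–vector queries and, after an arbitrary history, runs (3) and (6). Let $W_t$ be the span of its queries before it computes $x^t$, and put $P_t=P_{W_t}$. Given the history, $P_t^\perp AP_t^\perp$ is the compression of a fresh GOE matrix, and the rest of $A$ is known. Hence the following quantities are known:
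$$p^t=P_ty^{t-1},\qquad w^t=P_t^\perp y^{t-1},\qquad h^t=x^t-P_t^\perp Aw^t,\qquad s_t=\|w^t\|^2.$$
Define $\dot p^t,\dot w^t,\dot h^t$ in the same way from $\dot y^{t-1},\dot x^t$, and put $\dot s_t=2\langle w^t,\dot w^t\rangle$. Set
$$\zeta_t=(h^t,p^t,s_t),\quad\dot\zeta_t=(\dot h^t,\dot p^t,\dot s_t),\quad N_t=\|(\dot h^t,\dot p^t,\dot w^t)\|,\quad\nu_t=\mathrm{dist}(\dot w^t,\mathbb Rw^t).$$

A *monitored step* $t$ queries $y^{t-1}$, $\dot y^{t-1}$ and possibly one other known vector. It then queries
$$m^t=\bar f_t(h^t,s_t)\qquad\text{and}\qquad\dot m^t=d^t\dot h^t+\tfrac12\bar f_t''(h^t,s_t)\dot s_t.$$
Here $d^t_i=f_t'(x^t_i)$ if $|\dot h_i^t|>N_t/\epsilon$, and $d_i^t=\bar f_t'(h_i^t,s_t)$ otherwise. Thus $\|d^t-\bar f_t'(h^t,s_t)\|\le C\epsilon$. The extra queries do not alter the iterates.

**Lemma 1.** *Fix $C_*,c_*>0$. Suppose $\dim W_t\le\epsilon^4n$, and that $h^t,p^t,w^t$ and two other known vectors $\mathsf z,\mathsf z'$ have norm at most $C_*$. Given the history, with probability at least $1-Ce^{-c\epsilon^4n}$, either $\|AP_{t+1}\|>3$ or the monitored step satisfies (a)–(d).*

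*(a) $\|\zeta_{t+1}-\mathcal T_t\zeta_t\|\le C\epsilon$, $\ |s_{t+1}-\langle V_t(h^t,s_t)\rangle|\le C\epsilon s_t$, and $\|x^t-h^t\|\le2\sqrt{s_t}$.*

*(b) $\mathrm{emp}(\omega,\mathsf z,\mathsf z',h^t,x^t)$ is within $o(1)$ in $\mathsf W_2$ of the law of $(\omega_i,\mathsf z_i,\mathsf z_i',h^t_i,h^t_i+\sqrt{s_t}Z)$ with $i$ uniform. The $o(1)$ does not depend on the history.*

*(c) $\|\dot\zeta_{t+1}-\mathcal L_t[\zeta_t,d^t]\dot\zeta_t\|\le C\epsilon N_t$.*

*(d) If $\gamma_t,s_t,s_{t+1}\ge c_*$, then*
$$\big|\|\dot x^t\|-\nu_t\big|+\big|\|\dot y^t\|-\gamma_t\nu_t\big|\le C(\|\dot\zeta_t\|+\epsilon N_t),\qquad\gamma_t\nu_t-C\epsilon N_t\le\nu_{t+1}\le\|\dot y^t\|,$$
$$\|f_t''(x^t)\dot x^t\|_1\ge\tfrac12\|f_t''(x^t)\|_1\nu_t-C\epsilon N_t.$$

A step satisfying (a)–(d) is called *successful*. The error in $s_{t+1}$ is relative to $s_t$, so even exponentially small amounts of fresh randomness can be tracked as they grow.

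### 3.3 Excluding parameters

Assume now that $\chi>1$. Take independent $z_1,\dots,z_k\sim\mathcal N(0,I_n)$. For $u\in\mathbb R^k$ put $z_u=\sum_ju_jz_j$ and
$$M_ux=z_u\langle y^0,x\rangle+y^0\langle z_u,x\rangle,\qquad A_u=A+\tau M_u,\qquad\tau=e^{-6\lambda T}.$$
W.h.p., $\|M_u\|\le C|u|$ for all $u$. This perturbation is used only in the proof.

Run (3) with $A_u$. The derivative $\dot{\mathbf x}^t_a$ of $\mathbf x^t(u)$ in direction $a$ solves (6) with the additional forcing $\tau M_ay^t$. Put $J_{r,t}=\partial\mathbf x^t/\partial\mathbf x^r$ and $\Lambda_{r,t}=\prod_{r\le j<t}\gamma_j$.

Fix a small $\eta>0$. A time $t\ge2T_0$ is *regular* for $u$ if the following three conditions hold. The reference $h_t^\star$ is always built from $A$.

**(R1)** $\mathrm{emp}(\omega,h^\star_t,x^{t-2},x^t)$ is within $\eta$ in $\mathsf W_2$ of the law of $(\Omega,H_t,H_t+\sqrt{s^\star_t}Z',H_t+\sqrt{s^\star_t}Z)$.

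**(R2)** For all $a,a'\in\mathbb R^k$ and $t-T_0\le j<t-1$,
$$\|\dot x_a^t\|,\ \|\dot y_a^{t-1}\|\in(1\pm T^{-1})\gamma_{t-1}\|\dot x_a^{t-1}\|,\qquad|\langle\dot y_a^{t-1},\dot y_{a'}^j\rangle|\le T^{-1}\|\dot y_a^{t-1}\|\,\|\dot y^j_{a'}\|,$$
$$\|f_t''(x^t)\dot x^t_a\|_1\ge\big(\tfrac12\|f_t''(x^t)\|_1-T^{-1}\big)\|\dot x_a^t\|.$$

**(R3)** For every coordinate vector $e$ of $\mathbb R^{2n}$ and every $r$ with $\max(2T_0,t-T)\le r\le t-2T_0$,
$$\|J_{r,t}e\|\le(1+T^{-1})\max_{r\le j<t}\Lambda_{j,t}\|J_{r,j}e\|.$$

Let $\mathcal S_t$ be the set of $u$ in the unit ball $\mathbb B^k$ for which all times in $[2T_0,t]$ are regular and the following initial condition holds.

**(R0)** $\mathsf W_2(\mathrm{emp}(\omega,x^j),\pi\otimes\mathcal N(0,q_j))\le\eta$ for $j<2T_0$, and $\|\dot x_a^{2T_0}\|\ge\tau|a|$ for all $a$.

The next two results hold for all small $\eta$ and all $R\ge R(\eta)$.

**Proposition 2.** *If $u$ is uniform on $\mathbb B^k$, then $u\in\mathcal S_{10T}$ w.h.p.*

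**Proposition 3.** *W.h.p., $\mathrm{vol}(\mathcal S_t\setminus\mathcal S_{t+1})\le e^{-2k}\,\mathrm{vol}(\mathbb B^k)$ simultaneously for all $t\ge10T$.*

**Comparison with earlier techniques.** Gaussian conditioning is due to Bolthausen (2014) and Bayati and Montanari (2011). Completing the answers to queries into independent Gaussian vectors follows Li and Wei (2022, 2024). They bound a residual that accumulates along the trajectory, which requires $\chi<1$. Lemma 1 instead moves every error into the frozen part, which contracts at the rate (4).

Local stability of AMP at finite $n$ was established for $\mathbb Z_2$-synchronization by Celentano, Fan and Mei (2023). Discarding parameters over time follows Jakobson (1981) and Benedicks and Carleson (1985). The rank argument in Lemma 4 is in the spirit of the smoothed analysis of tensor products by Bhaskara et al. (2014).

## 4 Discussion

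For smooth denoisers, failure of the AT condition prevents AMP from converging but does not invalidate state evolution. Several questions remain.

- We do not know whether the horizon can be raised to $e^{cn}$, or whether the chaotic state eventually collapses. The critical case $\chi=1$ is not covered.
- Our error is $o(1)$ without a rate, and our denoisers are smooth and fixed in advance. Li and Wei (2024) obtain rates for adaptively tuned soft thresholding and Huber regression on their shorter horizon. Theorem 1 does not contain those results.
- Lemma 1 uses Gaussianity, and we do not address other designs.

---

# APPENDIX

## A Proof of the main theorems

### A.1 Proof of Theorem 1

If $\chi<1$, then $(x^t,y^{t-1},0)$ is an exact orbit of the maps $\mathcal T_t$, and it equals $\zeta_t^\star$ at $t=R+1$. Proposition 1(i) and (5) give (a), in fact for all $t$.

Let $\chi>1$. By Propositions 2 and 3, a uniform $u$ lies in $\mathcal S_{\lceil e^k\rceil}$ w.h.p. Also $e^k\ge t_n$ for large $n$. For the orbit of $A_u$, conditions (R0) and (R1) give (a) and (b) with error $\eta+o(1)$.

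For (c), condition (R1) gives $\gamma_j^2=\chi_j+o_\eta$, where $o_\eta$ denotes a quantity that vanishes with $\eta$. By (R0) and (R2),
$$\|\partial x^t/\partial A\|\ge\|\dot x^t_a\|/\|\tau M_a\|\ge ce^{-2t/T}\Lambda_{2T_0,t}.$$
By variation of constants and (11) below,
$$\|\partial x^t/\partial A\|\le C\sum_{r\le t}\|J_{r,t}\|\le tL^{C(1+t/T)}e^{(\lambda+o_\eta)t}.$$
For $t\ge\log^3n$, both bounds are $e^{(\lambda+o_\eta+o(1))t}$.

Finally, conditionally on $(z,u)$, the matrix $A_u$ is a Gaussian shift of $A$. On the event that $\|M_u\|\le C$, this shift has rank two and norm $O(\tau)$. Therefore
$$d_{\rm TV}\big((A_u,z,u),(A,z,u)\big)=o(1).\tag{7}$$
The conclusions transfer to $A$, and $\eta$ was arbitrary. ∎

### A.2 Proof of Theorem 2

Put $\varkappa=\sqrt{n/n_1}$ and realize $X$ as $\varkappa$ times the upper right $n_1\times n_2$ block of $A$. Let $\omega_i$ record $\varkappa$, the block containing $i$, and the corresponding entry of $\varepsilon$ or $\theta^\star$. In block form, take
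$$y^0=\varkappa(0,\theta^\star),\qquad f_1(x)=\varkappa(x_{(1)}+\varepsilon,\,0),\qquad f_2(x)=\varkappa\big(0,\,\theta^\star-\phi(\theta^\star+x_{(2)})\big).$$
Substitution into (3) gives $x^{2t-1}_{(1)}=r_t-\varepsilon$ and $x^{2t}_{(2)}=\theta_{t+1}-\theta^\star$. Also $q_{2t}=q_{2t-1}+\sigma^2=v_t$, $\chi_1=1$ and $\chi_2=\alpha\mathbb E\phi'(\Theta+\sqrt{v_\star}Z)^2$. Apply Theorem 1 and restrict to the second block. ∎

## B Proof of Proposition 1

**Step 1: two scalar facts.**

**(S1)** Suppose that random variables $(\omega,h)$ and a number $s>0$ are such that $\mathrm{Law}(\omega,h+\sqrt sZ)$ is within $3\eta$ of $\pi\otimes\mathcal N(0,q^\star_t)$. Then
$$\mathbb EV_t(h,s)=(1+o_\eta)\Gamma_t(s\wedge q_t^\star).$$
To see this, take a sequence with $\eta\to0$ along which $s\to s_\infty$. Characteristic functions show that $s_\infty\le q_t^\star$ and that $(\omega,h)$ converges in law to $\pi\otimes\mathcal N(0,q_t^\star-s_\infty)$. The function $V_t(h,s)/s$ is bounded and continuous, including at $s=0$. Since $\Gamma_t(s)/s\ge c$ when $\chi_t>0$, the claim follows in that case, which is the only one we use.

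**(S2)** Let $\chi>1$. If $s_{t+1}=(1+o_\eta)\Gamma_t(s_t\wedge q_t^\star)$ and $s_1>0$, then $s_t=s_t^\star+o_\eta$ after $C_\eta\log(2+1/s_1)$ steps. Indeed, $\Gamma=\Gamma_2\circ\Gamma_1$ is nondecreasing, while $\Gamma(s)/s$ is nonincreasing, starts at $\chi>1$, and equals 1 only at $s^\star_1$.

These facts give $\hat s_t-s_t^\star\to0$ when $\chi>1$. When $\chi<1$, both sequences vanish.

**Step 2: Gaussian representation.** Query $\hat m^0,\dots,\hat m^{R+2}$ in order. Let $a_j$ be the successive orthonormal directions, adding an arbitrary new direction whenever a query is redundant. Let $W$ be their span and $P=P_W$.

Complete the component of $Aa_j$ orthogonal to $a_1,\dots,a_j$ by an independent Gaussian vector in their span. This produces i.i.d. vectors $g_j\sim\mathcal N(0,I_n)$. With $\ell_W=\sum_jg_j\langle a_j,\cdot\rangle$,
$$A-P^\perp AP^\perp=\ell_W+\ell_W^*+o(1)$$
in operator norm.

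The law of large numbers for $(\omega,g_1,g_2,\dots)$ is uniform over bounded linear combinations of the $g_j$. Stein's identity and induction therefore give
$$\ell_W^*\hat m^t=\langle\bar f_t'\rangle\hat m^{t-1}+o(1),\qquad\hat h^{t+1}=\ell_W\hat m^t+o(1).$$
Thus the $\hat h^t$ are asymptotically jointly Gaussian, independent of $\omega$, with variances $q_t-\hat s_t$.

For jointly Gaussian, centered $H,H'$ of equal variance, the Hermite expansion gives $\mathbb E(\varphi(H)-\varphi(H'))^2\le\mathbb E\varphi'(H)^2\,\mathbb E(H-H')^2$. Hence $D_t=\lim_n\|\hat h^{t+2}-\hat h^t\|^2$ satisfies $D_{t+1}\le\theta_t^2D_t+o(1)$ as $t\to\infty$. By (4), $D_t\to0$. This proves (i).

**Step 3: a free model.** Condition on the queries and on the completions. We use the following consequence of the spectral inclusion theorem of Fan, Sun and Wang (2021, Section 4).

> Let $G$ be GOE, let $B_1,\dots,B_l$ be deterministic matrices of bounded norm, and let $\mathsf P$ be a fixed $*$-polynomial. Then almost surely $\|\mathsf P(G,B)\|\le\|\mathsf P(\mathsf s,B)\|+o(1)$, where $\mathsf s$ is a standard semicircular element free from $M_n(\mathbb C)$ with its normalized trace.

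We may realize $\mathsf s=\ell_0+\ell_0^*$, where $\ell_0^*B\ell_0=\mathrm{tr}(B)I$ for every matrix $B$ (Shlyakhtenko, 1998). Concretely, $\ell_0\xi=1\otimes\xi$ on $\bigoplus_{j\ge1}M_n(\mathbb C)^{\otimes j}$, with matrices acting on the first factor. This space has the form $\mathbb C^n\otimes\mathcal M$. Scalar coordinates such as $\dot s$ now take values in $\mathcal M$, and vectors in $\mathbb R^n$ act as maps from $\mathcal M$.

Put $\ell=\ell_W+\ell_0P^\perp$. Since $\|B\ell_0\|^2=\mathrm{tr}(B^*B)$, replacing $P^\perp AP^\perp$ by $P^\perp\mathsf sP^\perp$ turns $A$ into $\ell+\ell^*+o(1)$.

Write $m_{t-1}$ for the second component of $\zeta_t^\star$, and evaluate all functions at the reference. Gaussian integration by parts gives, up to $o_R$ in norm,
$$\ell^*\,\mathrm{diag}\,\varphi(h_t^\star)\,\ell=\langle\varphi\rangle I+\langle\varphi''\rangle\,m_{t-1}\langle m_{t-1},\cdot\rangle,\qquad\ell^*\psi(h^\star_t,h^\star_j)=\langle\partial_1\psi\rangle m_{t-1}+\langle\partial_2\psi\rangle m_{j-1}.\tag{8}$$
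We use these with $\varphi=\bar f_t'$ or $\bar f_t'^2$, and with $\psi=\bar f_t''$, $V_t'$ or $\bar f_t'\bar f_j$. Hölder's inequality also gives, for every vector $e$,
$$\|\mathrm{diag}(e)\,\ell\|\le C\langle e^4\rangle^{1/4}.\tag{9}$$

**Step 4: contraction in the free model.** Consider $j_0$ successive maps $\mathcal L_t[\zeta_t^\star,d_t]$, with $d_t$ bounded entrywise and $\langle(d_t-\bar f_t')^4\rangle\le Cr_0$. Apply them to an input of norm one, and denote the states by $(\dot h^t,\dot m^{t-1},\dot s_t)$. In this step we omit errors of size $C_{j_0}(o_R+r_0^{1/4})$.

Put $\varrho^t=\dot h^t-\ell\dot m^{t-1}$. By (9),
$$\dot m^t=\bar f_t'\,\ell\dot m^{t-1}+d_t\varrho^t+\tfrac12\bar f_t''\dot s_t.$$
Apply $\ell^*$ and use (8) and (9). The Onsager terms cancel everything except
$$\varrho^{t+1}=B_t\varrho^t,\qquad B_t\varrho:=\ell^*(\bar f_t'\varrho)-m_{t-1}\langle\bar f_t'',\varrho\rangle.$$
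Relation (8) also gives
$$B_tm_j=\langle\bar f_t'\bar f_j'\rangle m_{j-1},\qquad\|B_t^*a\|\le\theta_t\|a\|+C\|\langle m_{t-1},a\rangle\|.$$
Since $|\langle\bar f_t'\bar f_j'\rangle|\le\theta_t\theta_j$, products of the $B_t$ send each $m_j$ to zero exponentially fast. In the backward recursion $a_t=B_t^*a_{t+1}$, the term $\langle m_{t-1},a_{t+1}\rangle$ therefore decays exponentially. By (4), so does $\|a_t\|$. Hence $\varrho^t$ decays exponentially.

Next put $\dot c_t=2\langle m_{t-1},\dot m^{t-1}\rangle$. By (8), up to $O(\|\varrho^t\|)$,
$$\dot c_{t+1}=\langle\bar f_t'^2+\bar f_t\bar f_t''\rangle\dot c_t+\langle\bar f_t\bar f_t''\rangle\dot s_t,\qquad\dot s_{t+1}=\tfrac12\langle V_t''\rangle\dot c_t+\langle\partial_sV_t\rangle\dot s_t.$$
In the coordinates $(\dot c+\dot s,\dot s)$ this system is triangular, with diagonal entries $Q_t'(q_t^\star)$ and $\theta_t^2$. It decays exponentially by Assumption 2 and (4). Finally,
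$$\|\dot m^t\|\le\theta_t\|\dot m^{t-1}\|+C\|(\dot c_t,\dot s_t,\varrho^t)\|.$$
The product thus has norm at most $Ce^{-cj_0}+C_{j_0}(o_R+r_0^{1/4})$, with constants independent of $R$.

**Step 5: uniformity.** Apply the quoted theorem to the nine blocks of the product. Choose $j_0$ large and then $r_0$ small. For every large $R$ and each fixed sequence $(d_t)$, the actual product has median norm at most $1/8$. This is uniform in $(d_t)$, because the theorem applies to every bounded sequence of deterministic matrices.

On $\{\|G\|\le3\}$, the norm of the product is $C_{j_0}$-Lipschitz in $G$. By Gaussian concentration, it exceeds $1/4$ with probability at most $e^{-c_{j_0}n}$.

Every $d$ allowed in (ii) is entrywise within $\sqrt{r_0}$ of a vector that agrees with the reference $\bar f_t'$ outside $Cr_0n$ coordinates and takes grid values on those coordinates. There are at most $\exp(Cj_0nr_0\log(1/r_0))$ sequences of such vectors, so a union bound applies for small $r_0$. Undoing the rounding and replacing $\zeta_t^\star$ by $\zeta_t$ changes each factor by $O(\sqrt{r_0})$. All allowed products of length $j_0$ therefore have norm at most $1/2$, which proves (ii). ∎

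## C Monitored steps

### C.1 Proof of Lemma 1

Drop the index $t$ and normalize $N=1$; if $N=0$, the dotted claims are trivial. All estimates below hold outside an event of probability $Ce^{-c\epsilon^4n}$, and we assume $\|AP_{t+1}\|\le3$.

**Step 1: independent coordinates.** Let $I=\{i:|\dot h_i|>1/\epsilon\}$, so that $|I|\le\epsilon^2n$. Put
$$U_0=W+\mathrm{span}(w,\dot w),\qquad U_1=U_0+\mathbb R^I=\mathbb R^I\oplus\mathbf 1_{I^c}U_0,\qquad U=W_{t+1}.$$
For $a\in U_0\ominus W$, complete $P_{U_1}^\perp Aa$ by an independent Gaussian vector in $\mathbf 1_{I^c}U_0$. This defines a linear map $a\mapsto\mathsf Ga\in\mathbb R^{I^c}$ with independent Gaussian coordinates and $\mathbb E(\mathsf Ga)_i(\mathsf Ga')_i=\langle a,a'\rangle$.

The map $\mathsf G$ is independent of $P_{U_1}AP_{U_0}$ and of $P_{U_0}^\perp AP_{U_0}^\perp$. It is therefore independent of $(x_i)_{i\in I}$, of $U$, and of
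$$U'=U+AW+A(U\ominus U_0),\qquad\dim U'\le4\epsilon^4n.$$
For unit $a\in U_0\ominus W$, the Gaussian vector $P^\perp Aa-\mathsf Ga$ lies in $U_1$. It has norm $O(\epsilon)$ on $I$ and $O(\epsilon^2)$ on $I^c$.

**Step 2: fluctuations.** Put $g=\mathsf Gw$, $\dot g=\mathsf G\dot w$, $\xi=y^t-m$ and $\dot\xi=\dot y^t-\dot m$. The vectors
$$\xi_0=\mathbf 1_{I^c}\big(f(h+g)-m\big),\qquad\dot\xi_0=\mathbf 1_{I^c}\big(f'(h+g)(\dot h+\dot g)-\dot m\big)$$
have independent centered coordinates, with sub-Gaussian norms $C\sqrt s$ and $C(1+|\dot h_i|)\le C/\epsilon$ respectively. Consequently,
$$\|\xi-\xi_0\|+\|P_{U'}\xi_0\|\le C\epsilon\sqrt s,\qquad\|\dot\xi-\dot\xi_0\|+\|P_{U'}\dot\xi_0\|\le C\epsilon.\tag{10}$$
To check the bound on $\dot\xi-\dot\xi_0$, note that the definition of $d$ cancels $f'(x)\dot h$ on $I$. On $I^c$, the $O(\epsilon^2)$ error in $x$ multiplies entries of size $O(1/\epsilon)$, apart from the tail $\dot g\mathbf 1_{|\dot g|>1/\epsilon}$, which has norm $O(\epsilon)$.

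**Step 3: averages.** Each average below has independent summands with sub-exponential norms at most $C(1+|\dot h_i|)$. By Bernstein's inequality it is within $\epsilon$ of its mean. The omitted coordinates contribute at most $C\langle(1+|\dot h|)\mathbf 1_I\rangle\le C\epsilon$. Stein's identity then gives, up to $O(\epsilon)$ and for unit $a\in U_0\ominus W$,
$$b=\langle\bar f'\rangle,\qquad\dot b=\langle\bar f''\dot h+\tfrac12\bar f'''\dot s\rangle,\qquad2\langle\xi_0,\dot\xi_0\rangle=\langle V'\dot h+\partial_sV\dot s\rangle,$$
$$\langle\mathsf Ga,\xi_0\rangle=b\langle a,w\rangle,\qquad\langle\mathsf Ga,\dot\xi_0\rangle=b\langle a,\dot w\rangle+\dot b\langle a,w\rangle.$$
The same argument applied to $\xi_0/\sqrt s$ gives $\|\xi_0\|^2=\langle V\rangle+O(\epsilon s)$.

**Step 4: claims (a)–(c).** For a unit vector $a\in U$, the vector $Aa-\mathsf GP_{U_0\ominus W}a$ is within $O(\epsilon)$ of $U'$. Hence
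$$P_UA\xi=bw+O(\epsilon),\qquad P_UA\dot\xi=b\dot w+\dot bw+O(\epsilon).$$
Now $p^{t+1}=m+P_U\xi$ and $w^{t+1}=\xi-P_U\xi$. By (10),
$$h^{t+1}=Ap^{t+1}+P_UAw^{t+1}-b(p+w)=Am-bp+O(\epsilon).$$
Likewise $\dot h^{t+1}=A\dot m-b\dot p-\dot bp+O(\epsilon)$. Together with Step 3, this proves (a) and (c).

For (b), let $\mathsf g$ be a standard Gaussian vector. The distance from $\mathrm{emp}(\omega,\mathsf z,\mathsf z',h,\mathsf g)$ to $\mathrm{emp}(\omega,\mathsf z,\mathsf z',h)\otimes\mathcal N(0,1)$ is 1-Lipschitz in $\mathsf g$ for the norm $\|\cdot\|$. Its mean is uniformly $o(1)$, as one sees by cutting a large compact set into small cells and applying the law of large numbers in each. Gaussian concentration finishes the proof of (b).

**Step 5: claim (d).** Write $\dot w=\beta w+\nu a$ with $a\perp w$ a unit vector, so that $\|\beta w\|\le C|\dot s|$. Then $g'=\mathsf Ga$ is independent of $g$, and $\dot x=\nu g'+O(\|\dot\zeta\|+\epsilon)$. Put $\psi=f'(h+g)g'$. As in Steps 2 and 3, up to $O(\epsilon)$,
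$$\|g'\|=1,\qquad f'(x)g'=\psi,\qquad\|\psi\|=\gamma,\qquad\langle\psi,\dot\xi_0\rangle=\gamma^2\nu,\qquad\langle\psi,\xi_0\rangle=0.$$
The first three relations give the estimates for $\|\dot x\|$ and $\|\dot y\|$. The multiple of $w^{t+1}$ closest to $\dot w^{t+1}$ has a bounded coefficient, so testing their difference against $\psi$ gives $\nu_{t+1}\ge\gamma\nu-C\epsilon$. The upper bound on $\nu_{t+1}$ is immediate. The last claim follows from Bernstein's inequality and the bound $\mathbb E|c+\nu Z|\ge\nu/2$, valid for every real $c$. ∎

### C.2 Regularity from successful steps

**Lemma 2.** *Suppose steps $t-T_0,\dots,t+1$ are successful, and $\|\zeta_j-\zeta^\star_j\|=o_R$ for $t-T_0\le j\le t+2$. Allow known forcing terms of norm at most $\varphi$ in (6), and put*
$$\Delta=\varphi+\epsilon\max_{t-T_0-1\le j\le t}\|\dot{\mathbf x}^j\|.$$
*Then (R1) holds at time $t+1$ with error $o_R$. Moreover, up to $O(\Delta)$,*
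$$\|\dot x^{t+1}\|=\|\dot y^t\|=\gamma_t\|\dot x^t\|,\qquad P_{t+1}\dot y^t=0,\qquad\|f''_{t+1}(x^{t+1})\dot x^{t+1}\|_1\ge\tfrac12\|f''_{t+1}(x^{t+1})\|_1\|\dot x^{t+1}\|.$$

Here and below, step $j$ uses $\mathsf z'=x^{j-2}$ whenever that vector is available.

*Proof.* Apply Lemma 1(b) at steps $t-1$ and $t+1$, and replace $h^{t\pm1}$ by $h^\star_{t+1}$. Proposition 1(i) then gives (R1), and the lower bounds required in Lemma 1(d) hold as well.

We have $N_j\le C(\|\dot{\mathbf x}^{j-1}\|+\varphi)$. Lemma 1(c), Proposition 1(ii) and $\vartheta^{T_0}\le\epsilon$ give $\|\dot\zeta_t\|+\|\dot\zeta_{t+1}\|\le C\Delta$. Now use $P_{t+1}\dot y^t=\dot p^{t+1}$ and apply Lemma 1(d) at steps $t$ and $t+1$. ∎

### C.3 Proof of Proposition 2

By (7), and because the reference is Lipschitz in the matrix, it suffices to treat the orbit of $A$ with accuracy $\eta/2$. Constants in this proof may depend on $R$.

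Divide the tangent vectors by $\tau$. Monitor steps $1,\dots,10T$ from the empty history, including the tangent solution for a unit direction $a$ from step 2 on. Use the extra query for a second direction $a'$. Condition on $z$, and take a union bound over $(a,a')$ in an $e^{-CT}$-net and over the coordinate solutions in (R3). Since $kT\ll\epsilon^4n$, w.h.p. every step whose hypotheses hold is successful.

We have $\zeta_1=(0,0,q_1+o(1))$. By Lemma 1(a), $\zeta_t=(\hat h^t,\hat m^{t-1},\hat s_t)+o(1)$ for $t\le R+2$. By (5), $\|\zeta_t-\zeta_t^\star\|=o_R$ afterwards. This verifies the hypotheses inductively and bounds $s_t,\gamma_t$ below. With Lemma 1(b), it also proves the first part of (R0).

Uniformly in $a$, we have $\dot y^1_a=\|y^0\|^2f_1'(x^1)z_a+o(1)$. The Gaussian frame $z$ has $k=o(n)$ columns and is independent of $x^1$ and $W_2$. Hence $\nu_2\ge c$.

The forcing is $O(1)$, so Lemma 1(c) and Proposition 1(ii) give $\|\dot\zeta_t\|\le C+C\epsilon\max_{j<t}N_j$. Also $N_t\le\nu_t+C\|\dot\zeta_t\|$. Lemma 1(d) therefore yields
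$$\gamma_t\nu_t-C\epsilon\max_{j\le t}\nu_j\le\nu_{t+1}\le\gamma_t\nu_t+C+C\epsilon\max_{j\le t}\nu_j.$$
Because $\epsilon T\to0$ and $\Lambda_{2,t}$ grows exponentially, $c\Lambda_{2,t}\le\nu_t\le C\Lambda_{2,t}$.

Thus $\|\dot{\mathbf x}^t_a\|\le C\Lambda_{2,t}$, and $\|\dot x^t_a\|\ge c\Lambda_{2,t}$ for $t\ge T_0$. This completes (R0). It also shows that $\Delta\le C\epsilon\|\dot x_a^t\|$ in Lemma 2 for $t\ge2T_0-1$. Since $W_{t+1}$ contains the earlier vectors $\dot y^j_{a'}$ and $\epsilon\ll T^{-1}$, that lemma gives (R1) and (R2). The same lemma applied to the coordinate solutions gives (R3). ∎

## D Geometry of the surviving parameters

Let $u\in\mathcal S_t$. For small $\eta$ and $2T_0\le r\le j\le t$,
$$\begin{gathered}ce^{0.99\lambda(j-r)}\le\Lambda_{r,j}\le Ce^{1.01\lambda(j-r)},\qquad\|\dot x^j_a\|=e^{O((j-r)/T)}\Lambda_{r,j}\|\dot x_a^r\|,\\ \|J_{r,j}\|\le L^{C(1+(j-r)/T)}\Lambda_{r,j}.\end{gathered}\tag{11}$$
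The first two bounds follow from (R1) and (R2). For the third, split time into blocks of length at most $T$. In each block, bound the first $2T_0$ steps by $L^C$, use (R3) for the rest, and sum over coordinate vectors.

Treating times before $2T_0$ in the same crude way and using (R0), we get for all $1\le r\le j\le t$
$$\|J_{r,j}\|\le L^Ce^{1.1\lambda(j-r)},\qquad\|\dot{\mathbf x}^j_a\|\le L^Ce^{-0.9\lambda(t-j)}\|\dot x^t_a\|,\qquad\tau|a|\le L^Ce^{-0.9\lambda t}\|\dot x_a^t\|.\tag{12}$$

Define the ellipsoid $\mathcal E_t(u,\rho)=\{u+a:\|\dot x^t_a(u)\|\le\rho\}$.

### D.1 Distortion and covering

**Lemma 3.** *Let $\rho\le e^{-T_1}$.*

*(i) Let $u\in\mathcal S_t$ and $u+a\in\mathcal E_t(u,\rho)$. Put $\rho_j=e^{-0.9\lambda(t-j)}\rho$. For $j\le t$ and all $b\in\mathbb R^k$,*
$$\|\mathbf x^j(u+a)-\mathbf x^j(u)-\dot{\mathbf x}^j_a(u)\|\le L^C\rho_j^2,\qquad\|\dot{\mathbf x}^t_b(u+a)-\dot{\mathbf x}_b^t(u)\|\le L^C\rho\,\|\dot x^t_b(u)\|.$$

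*(ii) Let $B\subset\mathcal S_t$ be measurable and let $\mathcal E$ be an ellipsoid. Suppose that, for each $u\in B$, the set $\mathcal E_t(u,\rho)$ lies in the twofold dilate of $\mathcal E$, and $B$ occupies at most a fraction $\beta$ of $\mathcal E_t(u,\rho)$. Then $\mathrm{vol}(B)\le20^k\beta\,\mathrm{vol}(\mathcal E)$.*

*Proof.* On bounded sets, the second derivative of one AMP step in the state and the matrix is at most $C\sqrt n$. Suppose the remainders in (i) are at most $\rho_i$ for $i<j$. By variation of constants and (12), the remainder at time $j$ is at most
$$L^C\sum_{i<j}e^{1.1\lambda(j-i)}\rho_i^2\le L^{C}\rho_j^2\le\rho_j.$$
This closes the induction. The derivative bound follows in the same way, with one factor $\rho_i$ replaced by $e^{-0.9\lambda(t-i)}\|\dot x^t_b\|$.

For (ii), take a maximal disjoint family of sets $\mathcal E_t(u_i,\rho/10)$ with $u_i\in B$. By (i), the norms defining two intersecting ellipsoids of this kind agree within a factor 2. The sets $\mathcal E_t(u_i,\rho)$ therefore cover $B$, and comparing volumes finishes the proof. ∎

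### D.2 Avoiding low-dimensional subspaces

Put $K=T^{12}$.

**Lemma 4.** *W.h.p. the following holds for every $t\ge T$, every $u\in\mathcal S_t$, and every subspace $W'$ with $\dim W'\le Kk/4$. The points $u'\in\mathcal E_t(u,e^{-T_1})$ satisfying*
$$\mathrm{dist}(y^j(u'),W')\le e^{-3T_1}\qquad\text{for all }t-T_0\le j\le t$$
*occupy at most a fraction $L^{-k/5}$ of that ellipsoid.*

*Proof.* Put $\delta=1/L$, which is smaller than every negative power of $n$, and $K'=5K$. Change coordinates in $\mathbb R^k$ so that $\|\dot x_a^t(u)\|=|a|$. Define the symmetric bilinear map
$$\beta_j(a,b)=f_j''(x^j)\,\dot x^j_a\,\dot x^j_b.$$

Since $\chi>1>\theta_1\theta_2$, the denoiser of at least one parity is not affine on a set of $\omega$ of positive probability. Call times of this parity *nonlinear*. At a nonlinear regular time $j$, conditions (R1), (R2) and the Paley–Zygmund inequality give a constant $c_1>0$ such that
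$$\#\{l:|f_j''(x_l^j)\dot x^j_{a,l}|\ge c_1\|\dot x^j_a\|\}\ge c_1n\qquad\text{for every }a.\tag{13}$$

Given a subspace $U$ with $\dim U\le Kk$, call $a\in\mathbb B^k$ *degenerate* if $b\mapsto P_U^\perp\beta_j(a,b)$ has norm at most $\delta^3$ on some subspace of dimension $k/2$. Call time $j$ *generic* if, for every such $U$, the degenerate vectors lie within $\delta$ of a subspace of dimension less than $K'$.

We use the following fact twice. If a compact set is not within $\delta$ of any subspace of dimension less than $K'$, then each member of a $K'$-tuple of maximal volume is more than $\delta$ away from the span of the others.

**Step 1: a nongeneric frame obeys many linear constraints.** Suppose a nonlinear time $j=t-O(1)$ is not generic. Choose degenerate $a_1,\dots,a_{K'}$ as in the fact above, with associated subspaces $F_1,\dots,F_{K'}$ of dimension $k/2$. Let $g_l\in\mathbb R^k$ be row $l$ of the frame $a\mapsto\dot x_a^j$, and put
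$$d_l=\big(f_j''(x^j_l)\dot x^j_{a_i,l}\big)_{i\le K'},\qquad F=\textstyle\bigoplus_iF_i\subset\mathbb R^{K'}\otimes\mathbb R^k.$$

The matrix with rows $P_F(d_l\otimes g_l)$ is within $n^C\delta^3$ of a matrix of rank at most $Kk$. Hence there is a subspace $S\subset F$ with $\dim S\le Kk$ such that the maps $R_lg=P_S^\perp P_F(d_l\otimes g)$ satisfy $|R_lg_l|\le n^C\delta^3$ for all $l$.

Call row $l$ *weak* if $\|R_l\|\le\delta^2$ on a subspace $G_l$ of dimension $3k/4$. We claim that at least $c_1n$ rows are not weak. Otherwise, (13) applied to linear combinations of the $a_i$ shows that the vectors $d_l$ of the weak rows are not all within $\delta/n$ of any hyperplane. We can then choose weak rows $l_1,\dots,l_{K'}$ such that
$$\Big|\sum_id_{l_i}\otimes b_i\Big|\ge\frac\delta n\max_i|b_i|\qquad\text{for all }b_i\in\mathbb R^k.$$
The space $\bigoplus_id_{l_i}\otimes G_{l_i}$ has dimension $3kK'/4$, so it meets $F$ in dimension at least $kK'/4>Kk$. The intersection contains a unit vector $\sum_id_{l_i}\otimes b_i$ orthogonal to $S$. This gives $1=|\sum_iR_{l_i}b_i|\le K'n\delta$, a contradiction.

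Each row that is not weak satisfies $k/4$ orthonormal linear constraints to accuracy $n^C\delta$. The constraints are determined by $(d_l)_l$, $(F_i)_i$ and $S$. These involve $O(Kn+K^2k^2)=o(nk)$ real parameters, which we round to accuracy $\delta^3/n^C$. The frame therefore lies within $n^C\delta$ of a member of a deterministic family $\mathcal F$ of $\delta^{-o(nk)}$ subspaces of $\mathbb R^{n\times k}$, each of codimension at least $c_1nk/4$.

**Step 2: some recent time is generic.** Let $j_1=\lceil100/c_1\rceil$. Fix the parity of $t$, and round the states on $[t-j_1,t]$ and the frame $\dot{\mathbf x}^{t-j_1}$ to accuracy $\delta$. There are at most $\delta^{-3nk}$ possible outcomes, regardless of $t$ and $u$.

For each outcome, run (6) with matrix $A$, using the rounded states as coefficients and querying $k$ vectors per step. By (12) the forcing is negligible, so this run reproduces the true frames within $n^C\delta$. By (R2), each block of queries, projected off the earlier blocks, has least singular value at least $1/n$.

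For fixed rounded data, consider a step at which this singular value bound holds. Off the $O(k)$ queried directions, the new frame is conditionally Gaussian with covariance at least $n^{-2}I$. The conditional probability that it lies within $n^C\delta$ of a member of $\mathcal F$ is at most
$$\delta^{-o(nk)}(n^C\delta)^{c_1nk/4-O(k^2)}\le\delta^{c_1nk/8}.$$
The window contains more than $40/c_1$ nonlinear times. The probability that this happens at all of them is at most $\delta^{5nk}$. A union bound shows that, w.h.p., every such window contains a generic time.

**Step 3: volume.** Let $j$ be a generic time in the window, and let $u'=u+e^{-T_1}a$ be as in the statement. By (3), $x^j(u')$ is within $Ce^{-3T_1}$ of $W'+AW'$. With $x=x^j(u)$, put
$$U=W'+f_j'(x)(W'+AW')+\mathbb R\big(f_j(x)-f_j'(x)x\big),$$
so that $\dim U\le Kk$. A second-order Taylor expansion of $f_j$ and Lemma 3(i) give
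$$\|P_U^\perp\beta_j(a,a)\|\le L^Ce^{-T_1}\le\delta^4.$$

Let $B\subset\mathbb B^k$ be the set of such $a$. For $a,b\in B$, polarization gives $\|P_U^\perp\beta_j(\frac{a-b}2,\frac{a+b}2)\|\le\delta^4$. Degenerate first arguments have relative volume at most $n^{Ck}\delta^{k-K'}$. For any other first argument, the admissible second arguments have relative volume at most $n^{Ck}\delta^{k/2}$. Hence
$$\big(\mathrm{vol}(B)/\mathrm{vol}(\mathbb B^k)\big)^2\le n^{Ck}\delta^{k/2}\le L^{-2k/5}.\qquad∎$$

## E Proof of Proposition 3

Put $\rho=e^{-3\lambda T}$ and $r=t-5T$. We replay the orbit on $[r,t+1]$ using queries to $A$.

**Step 1: only a few replays can fail.** In this step, real data are restricted to the grid $e^{-7\lambda T}\mathbb Z\cap[-n,n]$, and times are measured relative to $r$.

A *root* consists of the parity of $r$, a state $\mathbf x_0$, a linear map $\mathsf B:\mathbb R^k\to\mathbb R^{2n}$, and one vector for each parity to serve as $\mathsf z$ in Lemma 1. There are at most $e^{CnkT}$ roots.

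An *instruction* specifies a run of (3), together with two solutions of (6), through the following data.

- Vectors $a_0,a,a'\in\mathbb R^k$. The initial state is $\mathbf x_0+\rho\mathsf Ba_0$, and the initial tangents are $\mathsf Ba$ and $\mathsf Ba'$. Alternatively, both tangents vanish until a specified time, when the first is set to a specified coordinate vector.
- A switching time $j_*$. Steps $j\le j_*$ query $y^{j-1}$ and then the two vectors $\dot y^{j-1}$. Later steps are monitored, with the second tangent as the extra query.
- For each $j\le j_*$, a *kick* to be added to each of $y^j$ and the two $\dot y^j$. A kick is zero or $\pm2^ie$, where $|i|\le T^2$ and $e$ is a coordinate vector of norm one.

There are at most $e^{CkT}$ instructions. An instruction *fails* if one of its monitored steps satisfies the hypotheses of Lemma 1 and $\|AP_{j+1}\|\le3$, but is not successful.

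For a fixed root, execute $\mathsf N=kT^{10}$ fixed instructions in succession, retaining all earlier queries. By Lemma 1, they all fail with probability at most $e^{-c\mathsf N\epsilon^4n}$. Since $\mathsf N\epsilon^4n=nkT^2$ and $kT\ll\epsilon^4n$, we may take a union bound over roots and lists. W.h.p., no root admits $\mathsf N$ successive failing instructions. This event does not depend on $t$.

Work on this event and on $\{\|A\|\le3\}$. For each root, choose a maximal list of successive failing instructions, and let $W$ be the span of its queries. Then
$$\dim W\le30kT^{11},\qquad\text{and no instruction executed next can fail.}\tag{14}$$

**Step 2: most parameters are transversal to $W$.** Let $B=\mathcal S_t\setminus\mathcal S_{t+1}$, fix $u_0\in B$, and put $\mathcal E=\mathcal E_r(u_0,\rho)$. Choose coordinates in which $\|\dot x_a^r(u_0)\|=|a|$. Form a root by rounding $\mathbf x^r(u_0)$, the frame $\dot{\mathbf x}^r(u_0)$ and $h^\star_1,h^\star_2$. Let $W$ be its subspace from (14).

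Set $t_i=t-3T/2+iT_1^3$ for $0\le i\le T_1$. For $i\ge1$, call $u\in B\cap\mathcal E$ *$i$-transversal* if there are a unit vector $e_i\perp W$ and a time $r_i\in[t_i-T_0,t_i]$ such that
$$|\langle e_i,y^{r_i}(u)\rangle|\ge e^{-3T_1},\qquad|\langle e_i,y^j(u)\rangle|\le e^{-\lambda T_1^3/2}\quad(r\le j\le t_{i-1}).$$

Given $u\in B\cap\mathcal E$, let $W'=W+\mathrm{span}\{y^j(u):r\le j\le t_{i-1}\}$. Consider a point $u'$ of $B\cap\mathcal E\cap\mathcal E_{t_i}(u,e^{-T_1})$ outside the exceptional set of Lemma 4. Some $y^{r_i}(u')$ is then far from $W'$, and we take $e_i$ to be its normalized projection off $W'$. By (12) and Lemma 3(i), $u'$ is $i$-transversal.

By (12), these small ellipsoids lie in the twofold dilate of $\mathcal E$, since $0.9\lambda(t_i-r)\ge3.15\lambda T$. Lemma 3(ii) shows that the points that fail to be $i$-transversal for some $i$ have volume at most
$$T_1\,20^kL^{-k/5}\,\mathrm{vol}(\mathcal E).\tag{15}$$

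We now show that no $u\in B\cap\mathcal E$ is $i$-transversal for every $i$. Suppose $u$ is such a point. Let $E=\mathrm{span}\{y^{r_i}(u)\}_i$. For a subspace $W''$, let $\Pi(W'')$ be the volume spanned by the $T_1$ vectors $P^\perp_{W''}y^{r_i}(u)$. Every nonidentity permutation in the determinant below uses an entry with $i'<i$, so
$$\Pi(W)\ge\big|\det\langle e_i,y^{r_{i'}}\rangle\big|\ge e^{-3T_1^2}-T_1!\,C^{T_1}e^{-\lambda T_1^3/2}\ge e^{-4T_1^2}.\tag{16}$$

**Step 3: a replay that shadows the orbit.** Fix either two unit directions $a,a'$ as in (R2), or a coordinate solution as in (R3) for time $t+1$. Replay the orbit of $u$ and these tangents after the maximal list, rounding their coordinates to the grid.

Let $\kappa=e^{-\sqrt{T_0T_1}}$. Up to a factor 2, use kicks of size $\kappa/\Lambda_{j,t}$ for $y^j$ and $\kappa\Lambda_{r,j}$ for the tangents. A coordinate solution starts after time $t-T$ and receives no kicks.

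If $W''$ is the currently queried space, then $\dim(W''+E)\le n/2$, so some unit coordinate vector is at distance at least $1/2$ from $W''+E$. We choose that vector and a sign so that the kicked query $\mathsf q$ satisfies
$$\mathrm{dist}(\mathsf q,W''+E)\ge\tfrac12\,(\text{kick size}).\tag{17}$$

By Lemma 3(i), the initial state has error at most $L^C\rho^2$, and the initial tangents have error at most $L^C\rho$. Also $\|A_u-A\|\le C\tau$, and the tangent forcing is at most $L^Ce^{-0.9\lambda r}$ by (12). All of these errors are smaller than the corresponding kicks. Variation of constants and (11) show that, whatever the switching time, the replay has errors at most
$$L^C\kappa/\Lambda_{j,t}\ \text{ in the state},\qquad L^C\kappa\Lambda_{r,j}\ \text{ in the tangents}\qquad(r\le j\le t+1).\tag{18}$$
The quadratic terms are absorbed by induction, as in Lemma 3, because $L^C\kappa\to0$ for every fixed $C$. For a coordinate solution, $r$ is replaced by its starting time in the tangent bound.

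**Step 4: the replay acquires fresh randomness.** First consider the kicked queries through time $t-T$, without monitoring. Adding a query $\mathsf q$ to $W''$ changes $\Pi$ according to
$$\Pi(W''+\mathbb R\mathsf q)=\Pi(W'')\,\frac{\mathrm{dist}(\mathsf q,W''+E)}{\mathrm{dist}(\mathsf q,W'')}.$$
By (18), the final value of $\Pi$ is at most $e^{-\lambda TT_1/2}$. There are at most $13T$ queries. In view of (16) and (17), one of them satisfies
$$\mathrm{dist}(\mathsf q,W'')\ge\tfrac12e^{\lambda T_1/30}\,(\text{kick size}).$$
A tangent query has norm at most $C/\kappa=e^{o(T_1)}$ times its kick size. So $\mathsf q$ is a kicked vector $y^{j_*}$ with $j_*\le t-T$.

Take this $j_*$ as the switching time. Then
$$\sqrt{s_{j_*+1}}\ge e^{\lambda T_1/40}/\Lambda_{j_*+1,t}.\tag{19}$$
By (18) the replay stays bounded, and it has queried fewer than $\epsilon^4n$ directions, including $W$. By (14), all its monitored steps are successful.

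**Step 5: the randomness grows to its stationary level.** As long as $\sqrt{s_j}\le\epsilon$, we have $\langle V_j(h^j,s_j)\rangle/s_j=\gamma_j^2+O(\epsilon)$. Lemma 1(a) then gives
$$\sqrt{s_{j+1}}\ge(1-C\epsilon)\gamma_j\sqrt{s_j}.$$
By (18), we may use the $\gamma_j$ of the true orbit here. Since $\epsilon T\to0$, (19) implies that $\sqrt{s_j}>\epsilon$ at some time $j\le t-\lfloor T_1/50\rfloor$.

The true orbit satisfies (R1) through time $t$. By (18), Lemma 1(a,b) and (S1),
$$s_{j+1}=(1+o_\eta)\Gamma_j(s_j\wedge q^\star_j).$$
By (S2), $s_j=s_j^\star+o_\eta$ after $O(\log T)$ further steps. Lemma 1(b), with $\mathsf z$ the rounded vector $h_j^\star$, and (R1) now give
$$\|h^j-h_j^\star\|^2=\|x^j-h_j^\star\|^2-s_j+o(1)=o_\eta.$$
Also $p^{j+1}=\bar f_j(h^j,s_j)+O(\epsilon)$. For small $\eta$ and large $R$, the state $\zeta_j$ therefore comes within $r_0/(2C_0)$ of $\zeta_j^\star$ before time $t-T_1/100$. By (5),
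$$\|\zeta_j-\zeta_j^\star\|=o_R\qquad(t-T_0\le j\le t+2).$$

**Step 6: conclusion.** Lemma 2 now applies to the replay, and (18) transfers its conclusions to the true orbit.

- It gives (R1) at time $t+1$ once $R$ is large in terms of $\eta$.
- For the directions $a,a'$, (11) gives $\Delta\le C\epsilon\|\dot x_a^t\|$. The space $W_{t+1}$ contains the earlier queries of the second tangent. Since $\epsilon\ll T^{-1}$, all parts of (R2) follow.
- For a coordinate solution, it gives $\|\dot{\mathbf x}^{t+1}\|\le\gamma_t\|\dot{\mathbf x}^t\|+C\epsilon\max_{j\le t}\|\dot{\mathbf x}^j\|$. Since $\Lambda_{j,t+1}\ge c$, this implies (R3).

The tangents were arbitrary, so time $t+1$ is regular for $u$. This contradicts $u\in B$.

Thus (15) bounds the whole volume of $B\cap\mathcal E_r(u_0,\rho)$, for every $u_0\in B$. By (12) and $r\ge5T$, these ellipsoids lie in $2\mathbb B^k$. A second application of Lemma 3(ii) gives
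$$\mathrm{vol}(B)\le T_1\,400^kL^{-k/5}\,\mathrm{vol}(\mathbb B^k)\le e^{-2k}\,\mathrm{vol}(\mathbb B^k).\qquad∎$$
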